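\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\agl}{AGL}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\vf}{\varphi}
\newcommand{\zzz}{\mathbb Z}
\newcommand{\fff}{\mathbb F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\mn}{\medskip\noindent}

\begin{document}

\title[Random colorings of locally finite graphs]
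{Random colorings of locally finite graphs:\\
Lehner's Conjecture and its sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vertex coloring is \emph{asymmetric} if the identity is the only
automorphism that preserves it. A graph has \emph{infinite motion} if every
other automorphism moves infinitely many vertices. Babai proved, using the
Classification of Finite Simple Groups, that connected locally finite graphs
with infinite motion have an asymmetric 2-coloring. We prove Lehner's
conjecture that \emph{almost every 2-coloring of such a graph is asymmetric}.
We also find the exact threshold: independent colors drawn from a distribution
$\nu$ are almost surely asymmetric for all of these graphs if and only if
$\sum_c\nu(c)^2\le 1/\sqrt2$. The main technical result is that in a compact
permutation group with infinite motion, the stabilizer of a random coloring
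almost surely lies in a fixed solvable subgroup of bounded derived length.
The proofs do not use the Classification, and they remove it from Babai's
theorems on graphs and on inverse limits.
\end{abstract}

\maketitle

\section{Introduction}

A coloring of the domain of a permutation group is \emph{asymmetric} if its
stabilizer is trivial. The group has \emph{infinite motion} if each of its
non-identity elements moves infinitely many points. For a graph, both terms
refer to the automorphism group acting on the vertices. A graph is
\emph{locally finite} if all its degrees are finite.

Tucker~\cite{tucker} conjectured that a connected locally finite graph with
infinite motion has an asymmetric 2-coloring. Babai~\cite{babai} proved this
with the help of the Classification of Finite Simple Groups (CFSG).
Lehner~\cite{lehnerLC} extended the theorem to locally compact permutation
groups, and Lei, Wang, and Zhao~\cite{lwz} extended that result to colorings
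from arbitrary lists of size two. These proofs construct special colorings.
In 2013, Lehner~\cite[Conjecture 1.2]{lehner13} had proposed a stronger form of
Tucker's conjecture: \emph{if the vertices are colored by independent fair
coin flips, then the coloring is almost surely asymmetric.}

We prove this conjecture and determine how unfair the coins may be.
The \emph{collision probability} of a distribution $\nu$ on a countable set of
colors is $\sum_c\nu(c)^2$. For a fair coin it is $1/2$.

\begin{theorem}[Lehner's Conjecture, sharp form]\label{thm:main}
Let $X$ be a countable locally finite graph with infinite motion. Color the
vertices independently, each according to its own distribution with collision
probability at most $1/\sqrt2$. Then the coloring is almost surely asymmetric.
\end{theorem}

\begin{theorem}[The threshold is optimal]\label{thm:sharp}
There is a connected, vertex-transitive, 6-regular graph $X_0$ with infinite
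motion that has the following property. If its vertices are colored
independently according to a common distribution with collision probability
greater than $1/\sqrt2$, then the coloring is almost surely not asymmetric.
\end{theorem}

Thus, if each vertex is red with probability $p$ and blue otherwise, then the
coloring is almost surely asymmetric for every graph in
Theorem~\ref{thm:main} exactly when
\[
 \min\{p,1-p\}\ \ge\ \frac{1-\sqrt{\sqrt2-1}}{2}=0.1782\ldots
\]
Theorem~\ref{thm:main} also shows that almost every coloring from given lists
of size two is asymmetric.

Unlike the existence theorems, Lehner's Conjecture does not extend to all
compact permutation groups. What matters is the arity of the relations that
define the group. A permutation group $G$ is \emph{$k$-closed} if it contains
every permutation that agrees, on each set of at most $k$ points, with some
element of $G$. Automorphism groups of graphs are 2-closed.

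\begin{theorem}[Random coloring of $k$-closed groups]\label{thm:closed}
Let $k\ge2$, and let $G$ be a locally compact $k$-closed permutation group with
infinite motion on a countable set. A coloring with independent values is
almost surely asymmetric in each of the following cases.
\begin{itemize}
\item[(a)] $k=2$ and all collision probabilities are at most $1/\sqrt2$.
\item[(b)] Each value is uniform on a set of $m\ge\max\{2,k-1\}$ colors.
\end{itemize}
If $2\le m<k-1$, then the conclusion in (b) fails for some compact $G$.
\end{theorem}

In particular, fair coins suffice for ternary relations and do not suffice for
relations of arity four.

The next theorem is our main technical result; it has no arity assumption.
For $0<q<1$, call a random coloring \emph{$q$-diffuse} if its values are
independent and no point receives any given color with probability greater
than $q$. We write $G_\gamma$ for the stabilizer of a coloring $\gamma$.

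\begin{theorem}[A solvable envelope]\label{thm:envelope}
For every $q<1$ there is an integer $L(q)$ with the following property. Let $G$
be a compact permutation group with infinite motion on a countable set, and let
$\gamma$ be a $q$-diffuse coloring. Then $G$ has a closed, non-random, solvable
subgroup $M$ of derived length at most $L(q)$ such that $G_\gamma\le M$ almost
surely.
\end{theorem}

None of our proofs uses CFSG. Theorem~\ref{thm:envelope} quickly gives Babai's
theorem on inverse limits (Section~\ref{sec:cfsg}), so we solve his
Problem~1(a)~\cite[Sec.~16]{babai}, which asks for CFSG-free proofs of that
theorem and of Tucker's conjecture. The graph $X_0$ gives a negative answer to
his Problem~2(a), on colorings with boundedly many red vertices in each sphere.

Our method starts with the permutations that preserve the coloring outside a
finite set. By the zero--one law, their closure $M$ is non-random. If $M$ is
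compact, each of its finite quotients is then the image of a finite permutation
group in which the stabilizer of a random coloring, with probability close to
one, still maps onto that quotient. Two results on finite groups show that
this forces $M$ to be solvable. We call a finite group \emph{monolithic} if it
has a unique minimal normal subgroup and this subgroup is nonabelian.
A \emph{section} of a group is a quotient of a subgroup.

\begin{theorem}[Monolithic images]\label{thm:mono}
For every $q<1$ there are $n_0$ and $\epsilon>0$ with the following property.
Let $G$ be a finite permutation group, $\gamma$ a $q$-diffuse coloring of its
domain, and $\vf:G\onto H$ an epimorphism onto a monolithic group. If
$\Pr[\vf(G_\gamma)=H]>1-\epsilon$, then $G$ has a monolithic section $H^*$ with
$|H|<|H^*|\le n_0!$.
\end{theorem}

\begin{theorem}[Images of solvable groups]\label{thm:solv}
For every $q<1$ there is an integer $L(q)$ with the following property. Let $G$
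be a finite solvable permutation group, $\gamma$ a $q$-diffuse coloring of its
domain, and $\vf:G\onto H$ an epimorphism. If $\Pr[\vf(G_\gamma)=H]>1/2$, then
$H$ has derived length at most $L(q)$.
\end{theorem}

Solvability reduces Theorem~\ref{thm:closed} to abelian subgroups. For these we
use $k$-closedness to build a search tree whose expected branching is at most
one. This last step is the source of both thresholds.

\subsection{Structure of the paper}
Section~\ref{sec:history} discusses earlier work and Section~\ref{sec:defs}
fixes notation. In Section~\ref{sec:almost} we derive
Theorem~\ref{thm:envelope} from the two finite theorems. Section~\ref{sec:abelian}
treats abelian groups and deduces Theorem~\ref{thm:main} and the positive part
of Theorem~\ref{thm:closed}. The finite theorems are proved in
Sections~\ref{sec:mono} and~\ref{sec:solv}, independently of
Sections~\ref{sec:almost} and~\ref{sec:abelian}. Section~\ref{sec:sharp}
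contains the counterexamples, Section~\ref{sec:cfsg} the application to inverse
limits, and Section~\ref{sec:open} some open problems.

\section{A brief history of symmetry breaking at random}\label{sec:history}

Random colorings entered the theory of finite permutation groups through the
counting arguments of Gluck~\cite{gluck} and Cameron, Neumann, and
Saxl~\cite{cns}. A permutation that moves $s$ points preserves a uniform
2-coloring with probability at most $2^{-s/2}$, and one sums over the group.
Russell and Sundaram~\cite{russell} stated the resulting Motion Lemma for graphs.

The same sum handles countable groups with infinite motion, but not uncountable
ones. Lehner~\cite{lehner13} showed that for a locally finite connected graph
with infinite motion, the stabilizer of a random 2-coloring is almost surely
nowhere dense and of Haar measure zero. He verified his conjecture for several
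classes, including trees and graphs satisfying certain growth conditions, and
showed that local finiteness cannot be omitted.

Babai~\cite{babai} reduced the existence problem to questions about setwise
stabilizers and epimorphisms of finite permutation groups. His coloring makes
the group solvable, then bounds its derived length, and finally makes it
trivial. We take both the language of epimorphisms and this order of steps from
him, and Lemma~\ref{lem:toprim} follows the outline of his reduction to
primitive groups. His bounds for solvable groups were sharpened by
Sabatini~\cite{sabatini} and Gluck~\cite{gluck25}.

These existence results do not transfer directly to random colorings. Some
subset of the domain of a solvable group has a stabilizer with bounded orbits,
but a random subset need not have this property. We control instead the image
of the stabilizer in a quotient.

\mn
{\bf Terminology.}\quad Asymmetric colorings are called \emph{distinguishing}
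in~\cite{lehner13,lwz} and in much of the graph theory literature. We follow
the terminology of~\cite{babai}.

\section{Definitions, notation: groups and random colorings}\label{sec:defs}

Permutation domains are countable, and groups act on the left. For standard
facts about permutation groups we refer to~\cite{dm}. Logarithms are natural
unless a base is shown.

\begin{notation}[Stabilizers]
For $G\le\sym(\Omega)$ and $\Delta\subseteq\Omega$, we write $G_\Delta$ for the
setwise stabilizer, $G_{(\Delta)}$ for the pointwise stabilizer, and $G^\Delta$
for the group induced on $\Delta$ by $G_\Delta$. The set of points moved by $g$
is $\supp(g)$.
\end{notation}

\begin{definition}[Compactness]
We give $\sym(\Omega)$ the topology of pointwise convergence. A subgroup $G$ is
\emph{compact} if it is closed and all its orbits are finite. It is
\emph{locally compact} if it is closed and $G_{(F)}$ is compact for some finite
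set $F$.
\end{definition}

\begin{definition}[Random coloring]
We name the colors by integers. A \emph{random coloring} is a function
$\gamma:\Omega\to\zzz$ whose values are independent random variables. They need
not have the same distribution. Permutations act on colorings by
$(g\gamma)(v)=\gamma(g^{-1}v)$.
\end{definition}

If all collision probabilities are at most $\theta<1$, then $\gamma$ is
$\sqrt\theta$-diffuse.

\begin{obs}\label{obs:basic}
Let $\gamma$ be a $q$-diffuse coloring of a finite set, and let $g$ be a
permutation that moves $s$ points.
\begin{itemize}
\item[(a)] The sum of the colors on a nonempty subset takes any given value
with probability at most $q$.
\item[(b)] $\Pr[g\gamma=\gamma]\le q^{s/2}$.
\item[(c)] If all collision probabilities are at most $\theta$, then
$\Pr[g\gamma=\gamma]\le\theta^{s/2}$.
\end{itemize}
\end{obs}
\begin{proof}
For (a), condition on all summands but one. For (b) and (c), consider a cycle
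of length $\ell\ge2$ whose points have distributions $\nu_1,\dots,\nu_\ell$.
It is monochromatic with probability $\sum_c\prod_i\nu_i(c)$. This is at most
$q^{\ell-1}\le q^{\ell/2}$. By H\"older's inequality it is also at most
$\prod_i\|\nu_i\|_\ell\le\prod_i\|\nu_i\|_2\le\theta^{\ell/2}$.
\end{proof}

Beyond textbook material, we use the following two results. Neither depends on
CFSG.

\begin{fact}[Kolmogorov--Rogozin inequality~\cite{rogozin}]\label{fact:KR}
There is an absolute constant $C$ such that the sum of the colors in a
$q$-diffuse coloring of $n$ points takes any given value with probability at
most $C/\sqrt{(1-q)n}$.
\end{fact}

\begin{fact}[Babai~\cite{annals,inventiones}]\label{fact:order}
Let $P$ be a primitive group of degree $n$ that does not contain $A_n$. Then
$\log|P|=O(\sqrt n\log^2n)$ if $P$ is not doubly transitive, and
$\log|P|\le\exp(O(\sqrt{\log n}))$ if it is. In particular, $\log|P|=o(n)$,
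uniformly in $P$.
\end{fact}

\section{Reduction of Lehner's Conjecture to abelian groups}\label{sec:almost}

In this section $G\le\sym(\Omega)$ is locally compact and $\gamma$ is a
$q$-diffuse coloring. We assume Theorems~\ref{thm:mono} and~\ref{thm:solv}.

\begin{definition}[Almost-stabilizer]
The \emph{almost-stabilizer} of $\gamma$ is
\[
 \Gamma=\{g\in G\mid \gamma(gv)=\gamma(v)\text{ for all but finitely many }v\}.
\]
\end{definition}

It is a subgroup containing $G_\gamma$, and recoloring finitely many points does
not change it.

\begin{lemma}[Zero--one law]\label{lem:01}
There is a non-random closed subgroup $M\le G$ such that the closure of $\Gamma$
equals $M$ almost surely.
\end{lemma}
\begin{proof}
The compact cosets $gG_{(F)}$, with $F$ finite, form a countable base of the
topology of $G$. Let $C\subseteq G$ be compact and let $F\subseteq\Omega$ be
finite. The pairs $(g,\gamma)\in C\times\zzz^\Omega$ with
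$\gamma(gv)=\gamma(v)$ for all $v\notin F$ form a closed set. Its projection to
$\zzz^\Omega$ is closed because $C$ is compact. Taking the union over $F$, we
see that $\Gamma\cap C\ne\emptyset$ is a measurable event. It is a tail event,
so its probability is $0$ or $1$ by Kolmogorov's zero--one law. Finally, the
closure of $\Gamma$ is determined by the members of the base that $\Gamma$
meets.
\end{proof}

The same projection argument shows that the other events considered below are
measurable. We now prove a form of Theorem~\ref{thm:envelope} for locally
compact groups. If $G$ is compact, we may take $U=M$.

\begin{theorem}[Main technical result]\label{thm:envelope1}
Assume that $G$ has infinite motion. Then every compact open subgroup $U$ of
$M$ is solvable of derived length at most $L(q)$.
\end{theorem}
\begin{proof}
Let $\calH$ be the class of all sections of finite continuous quotients of $U$.
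It is closed under taking sections.

\mn
Claim.\quad For every $H\in\calH$ and $\epsilon>0$ there are a finite
permutation group $P\in\calH$, an epimorphism $\vf:P\onto H$, and a $q$-diffuse
coloring $\gamma'$ of the domain of $P$ such that
$\Pr[\vf(P_{\gamma'})=H]>1-\epsilon$.

\medskip
First let $\psi:U\onto H$ be a continuous epimorphism. Exhaust $\Omega$ by finite
$U$-invariant sets $F_1\subseteq F_2\subseteq\cdots$. Let $\Gamma_i$ consist of
the elements of $U$ that preserve $\gamma$ on $\Omega\setminus F_i$. The
increasing union of these groups is $\Gamma\cap U$, which is almost surely dense
in $U$. Since $H$ is finite, there is an $i$ with
$\Pr[\psi(\Gamma_i)=H]>1-\epsilon$.

By infinite motion, $U$ acts faithfully on $\Omega\setminus F_i$. So the closed
subgroups $U_{(F_j\setminus F_i)}$, $j>i$, decrease and have trivial
intersection. By compactness, one of them lies in the open subgroup $\ker\psi$.
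For this $j$, the map $\psi$ factors through $P=U^{F_j\setminus F_i}$. The
image of $\Gamma_i$ in $P$ preserves the restriction $\gamma'$ of $\gamma$. This
proves the Claim for quotients of $U$.

If $\vf(P_{\gamma'})=H$ and $H_1\le H$, then the stabilizer of $\gamma'$ in
$\vf^{-1}(H_1)$ maps onto $H_1$, and hence onto every quotient of $H_1$. So the
Claim holds for all sections.

\medskip
Let $H\in\calH$ be monolithic. By the Claim and Theorem~\ref{thm:mono}, there
is a monolithic $H^*\in\calH$ with $|H|<|H^*|\le n_0!$. We can repeat this
step indefinitely, which is absurd. Hence $\calH$ contains no monolithic group.
In particular it contains no nonabelian simple group, so all its members are
solvable.

Now the groups $P$ in the Claim are solvable. By Theorem~\ref{thm:solv}, every
member of $\calH$ has derived length at most $L(q)$. The same holds for $U$,
which embeds in the product of its finite continuous quotients.
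\end{proof}

\begin{corollary}[Reduction to abelian groups]\label{cor:abelian}
Assume that $G$ has infinite motion. Then either $\Gamma=1$ almost surely, or
$G$ has a non-random compact abelian subgroup $A$ such that
$\Gamma\cap A\neq1$ almost surely.
\end{corollary}
\begin{proof}
Choose a finite set $F$ with $G_{(F)}$ compact. Then $U=M_{(F)}$ is a compact
open subgroup of $M$, of countable index.

Suppose $U=1$, so that $M$ is countable. For each $g\in M\setminus\{1\}$ there
are infinitely many disjoint pairs $\{v,gv\}$ with $v\ne gv$. They receive two
different colors independently, each with probability at least $1-q$. Hence
$g\notin\Gamma$ almost surely, and therefore $\Gamma=1$ almost surely.

Otherwise $U$ has some derived length $\ell\ge1$. Let $A$ be the closure of the
last nontrivial term $U^{(\ell-1)}$ of its derived series. This group is compact
and abelian. Having derived length at most $\ell-1$ is a group law, and group
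laws pass to closures. Almost surely $\Gamma\cap U$ is dense in $U$, and then
$1\ne(\Gamma\cap U)^{(\ell-1)}\le\Gamma\cap A$.
\end{proof}

\section{The abelian case: proof of Theorems~\ref{thm:main}
and~\ref{thm:closed}}\label{sec:abelian}

In this section $G$, $k$, and the $q$-diffuse coloring $\gamma$ are as in case
(a) or (b) of Theorem~\ref{thm:closed}.

\begin{prop}\label{prop:abelian}
If $A\le G$ is compact and abelian, then $\Gamma\cap A=1$ almost surely.
\end{prop}

If $\Gamma\cap A\ne1$, then for some finite $A$-invariant set $F$ the closed
subgroup of $A$ that preserves $\gamma$ outside $F$ is nontrivial. This subgroup
meets a Sylow subgroup of the profinite abelian group $A$ nontrivially. There
are countably many primes, so we may assume that $A$ is a pro-$r$ group for a
prime $r$. On each of its orbits $O$, it induces a regular abelian group $A^O$
whose order $|O|$ is a power of $r$.

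\subsection{Forced moves}

A \emph{germ} is a non-identity permutation obtained by restricting an element
of $A$ to a finite $A$-invariant set. For $s\in A^O$, let $w(s)$ be the
probability that $s$ preserves $\gamma|_O$.

\begin{lemma}[Forcing lemma]\label{lem:force}
For every germ $\sigma$ there are $A$-orbits $O_1,\dots,O_l$ outside its domain,
with $l\le k-1$, and sets $\Sigma_i\subseteq A^{O_i}\setminus\{1\}$ such that
\begin{itemize}
\item[(i)] if $a\in A$ extends $\sigma$, then $a|_{O_i}\in\Sigma_i$ for some $i$;
\item[(ii)] $\sum_{s\in\Sigma_i}w(s)\le 1/(k-1)$ for every $i$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $F$ be the domain of $\sigma$, and extend $\sigma$ by the identity to a
permutation $\widehat\sigma$ of $\Omega$. By infinite motion,
$\widehat\sigma\notin G$. As $G$ is $k$-closed, there is a set $Y$ of at most
$k$ points on which no element of $A$ agrees with $\widehat\sigma$. It meets
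$F$, since otherwise the identity would agree. It is not contained in $F$,
since $\sigma$ is a germ. Let $O_1,\dots,O_l$ be the orbits that meet
$Y\setminus F$, so that $1\le l\le k-1$.

Every $a\in A$ that extends $\sigma$ moves a point of $Y\setminus F$. Therefore
the restrictions of these elements to $O_1\cup\dots\cup O_l$ form a coset $C$
of a subgroup of $\prod_iA^{O_i}$, and $1\notin C$.

\mn
Case (a).\quad Here $l=1$; take $\Sigma_1=C$. With $n=|O_1|$ we have
$|C|\le n/r$. Each element of $C$ moves all $n$ points. By
Obs.~\ref{obs:basic}(c), the sum in (ii) is at most $(n/r)2^{-n/4}$. This is
less than $1$ if $n$ is prime, and equals $1$ if $n=4$. Every other prime power
is at least $8$, and $(n/2)2^{-n/4}\le1$ for $n\ge8$.

\mn
Case (b).\quad Choose a complex character $\chi$ of $\prod_iA^{O_i}$ that takes
a constant value different from $1$ on $C$. Write $\chi=\prod_i\chi_i$, where
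$\chi_i$ is a character of $A^{O_i}$, and put
$\Sigma_i=A^{O_i}\setminus\ker\chi_i$. Then (i) holds. With $n=|O_i|$, an
element of order $e$ has $w(s)=m^{-n(1-1/e)}$. So the sum in (ii) is at most
\[
\begin{array}{ll}
 (n-1)m^{1-n} & \text{if $n$ is prime},\\
 2m^{-2} & \text{if } A^{O_i}\cong\zzz_2\times\zzz_2,\\
 m^{-2}+2m^{-3} & \text{if } A^{O_i}\cong\zzz_4,\\
 (n-1)m^{-n/2} & \text{if } n\ge8.
\end{array}
\]
Since $m\ge2$, each of these is at most $1/m\le1/(k-1)$.
\end{proof}

The bound in (ii) can be attained, so summing over germs is not quite enough.
We also need the following estimate.

\begin{obs}\label{obs:delta}
There is a $\delta=\delta(q)>0$ such that, for every orbit $O$, the coloring
$\gamma|_O$ is asymmetric for $A^O$ with probability at least $\delta$.
\end{obs}
\begin{proof}
Let $n=|O|$. The probability of failure is at most $nq^{n/2}$ by
Obs.~\ref{obs:basic}(b), and this settles large $n$. For any $n$, the color of
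a given point occurs nowhere else in $O$ with probability at least
$(1-q)^{n-1}$. In that event $\gamma|_O$ is asymmetric, because $A^O$ is regular.
\end{proof}

\subsection{The search tree}

\begin{proof}[Proof of Prop.~\ref{prop:abelian}]
Fix a germ $\sigma_0$ with domain $F_0$. There are countably many germs. So it
suffices to show that almost surely no $a\in A$ both extends $\sigma_0$ and
preserves $\gamma$ outside $F_0$.

We build a non-random rooted tree whose nodes are labeled by germs; a label may
occur more than once. The root is $\sigma_0$. At a node $\sigma$, fix orbits
$O_i$ and sets $\Sigma_i$ as in Lemma~\ref{lem:force}. The children of $\sigma$
are those maps $\sigma\cup s$, with $s\in\Sigma_i$ for some $i$, that are germs.
A node is \emph{alive} if it preserves $\gamma$ on the part of its domain
outside $F_0$. Let $w(\sigma)$ be the probability of this event. Then
$w(\sigma_0)=1$ and $w(\sigma\cup s)=w(\sigma)w(s)$.

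Let $E$ be the event that there is an infinite path of alive nodes starting at
the root. By Lemma~\ref{lem:force}(i), an element $a$ as above would give such a
path. We show that $\Pr[E]=0$.

Let $W\supseteq F_0$ be finite and $A$-invariant. The nodes whose domains lie in
$W$ form a finite subtree. An \emph{exit} is a pair $(\sigma,O_i)$, where
$\sigma$ belongs to this subtree and $O_i$ is one of the orbits chosen at
$\sigma$, with $O_i\not\subseteq W$. Give this exit the weight $w(\sigma)$.

The total weight of the exits at a node $\sigma$ of the subtree and at its
descendants is at most $(k-1)w(\sigma)$. We prove this by induction from the
leaves, showing that each orbit $O_i$ chosen at $\sigma$ contributes at most
$w(\sigma)$. If $O_i\not\subseteq W$, it contributes one exit of that weight.
Otherwise it contributes at most
$(k-1)\sum_{s\in\Sigma_i}w(\sigma)w(s)\le w(\sigma)$, by the inductive
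hypothesis and Lemma~\ref{lem:force}(ii).

Let $Z_W$ be the number of exits whose node is alive. It is determined by
$\gamma|_W$, and we have shown that
\begin{equation}\label{eq:mean}
 \mathbb E Z_W\le k-1.
\end{equation}
An infinite path must leave the subtree through an exit. If $\gamma$ is
asymmetric on the orbit of that exit, then the next node of the path is not
alive. The colorings of the orbits outside $W$ are independent of each other
and of $\gamma|_W$. So Obs.~\ref{obs:delta} gives
\begin{equation}\label{eq:levy}
 \Pr\bigl[E\bigm|\gamma|_W\bigr]\le1-\delta^{Z_W}.
\end{equation}
Let $W$ run through an increasing sequence that exhausts $\Omega$. By L\'evy's
zero--one law, the left side of~\eqref{eq:levy} converges almost surely to the
indicator of $E$. Hence $Z_W\to\infty$ almost surely on $E$. By~\eqref{eq:mean}
and Fatou's lemma, $\Pr[E]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}(a),(b)]
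Prop.~\ref{prop:abelian} excludes the second alternative in
Cor.~\ref{cor:abelian}. So $G_\gamma\le\Gamma=1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X'$ be the union of one or two components of $X$. Its automorphisms extend
to $X$ by the identity, so $X'$ has infinite motion. Its automorphism group is
2-closed. It is also locally compact, because fixing one vertex in each
component leaves only finite orbits. By Theorem~\ref{thm:closed}(a), the
coloring is almost surely asymmetric on each of the countably many graphs $X'$.

Suppose that a color-preserving automorphism $g$ of $X$ moves a vertex of a
component $C$. If $gC=C$, then the coloring of $C$ is not asymmetric. If
$gC\neq C$, then $g$ on $C$ and $g^{-1}$ on $gC$ together form a nontrivial
color-preserving automorphism of $C\cup gC$. Almost surely neither happens.
\end{proof}

\section{Monolithic images: proof of Theorem~\ref{thm:mono}}\label{sec:mono}

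All groups and domains in this section and the next are finite.

\subsection{Three lemmas}

The first lemma converts one subset into a probability bound. Its last step is
the usual Schwartz--Zippel argument.

\begin{lemma}[Polynomial lemma]\label{lem:poly}
Let $G\le\sym(\Omega)$ and $\vf:G\onto H$. If $\vf(G_\Delta)<H$ for some
$\Delta\subseteq\Omega$, then every $q$-diffuse coloring $\gamma$ satisfies
$\Pr[\vf(G_\gamma)<H]\ge(1-q)^{|\Delta|}$.
\end{lemma}
\begin{proof}
Let $N=\ker\vf$, let $\calO$ be the $N$-orbit of $\Delta$, and put
\[
 f(\gamma)=\sum_{D\in\calO}\ \prod_{v\in D}\gamma(v).
\]
This polynomial is $N$-invariant. Choose $g\notin NG_\Delta$. Then
$g^{-1}\calO\neq\calO$, so $f(g\gamma)-f(\gamma)$ is a nonzero multilinear
polynomial of degree $|\Delta|$. It vanishes at $\gamma$ whenever
$G=NG_\gamma$.

A nonzero multilinear polynomial of degree at most $d$ is nonzero at $\gamma$
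with probability at least $(1-q)^d$. Indeed, if it is not constant, write it as
$xf_1+f_0$, where $f_1\ne0$ and the variable $x$ occurs in neither $f_0$ nor
$f_1$. Whenever $f_1$ is nonzero, at most one value of $x$ gives a root. Apply
induction to $f_1$.
\end{proof}

The second lemma is the commutator argument behind the subdirect product lemma
of~\cite[Sec.~10]{babai}, where it is credited to P.~P.~P\'alfy.

\begin{lemma}\label{lem:subdirect}
Let $\vf:K\to H$ be a homomorphism and $S\le H$ a perfect group. If
$K_1,\dots,K_t$ are normal in $K$ and $S\le\vf(K_i)$ for all $i$, then
$S\le\vf(\bigcap_iK_i)$.
\end{lemma}
\begin{proof}
We have $S=[S,S]\le\vf([K_1,K_2])\le\vf(K_1\cap K_2)$. Now use induction.
\end{proof}

The third lemma appears in~\cite[Sec.~8.1]{babai}; we give a short proof with a
different subset.

\begin{lemma}[Affine groups]\label{lem:affine}
For a prime $r$, some subset of $\fff_r^d$ has a solvable stabilizer in
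$\agl(d,r)$.
\end{lemma}
\begin{proof}
Take a complete flag $0=V_0<V_1<\dots<V_d$. Put $\Delta_0=V_0$ and
$\Delta_i=V_i\setminus\Delta_{i-1}$. For $i\ge1$, the set $\Delta_i$ is a
nonempty proper subset of $V_i$. If $i\ge2$, or if $i=1$ and $r>2$, then
$|\Delta_i|>|V_{i-1}|$, so the affine span of $\Delta_i$ is $V_i$.

An affine map that preserves $V_i$ and $\Delta_i$ also preserves $\Delta_{i-1}$
and its affine span. By downward induction, the stabilizer of $\Delta_d$
preserves $V_i$ for all $i\ge2$, and also $V_1$ if $r>2$. Its linear parts are
therefore block triangular, with diagonal blocks in $\gl(1,r)$ or $\gl(2,2)$.
Hence it is solvable.
\end{proof}

\subsection{Reduction to primitive groups}

Fix a monolithic group $H$ with minimal normal subgroup $S$. Then $S$ is
perfect, its centralizer in $H$ is trivial, and every nontrivial normal subgroup
of $H$ contains $S$. Fix $0<\epsilon\le1-q$. Call a triple $(G,\vf,\gamma)$
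\emph{resistant} if $G$ is a permutation group, $\vf:G\onto H$, the coloring
$\gamma$ is $q$-diffuse, and $\Pr[\vf(G_\gamma)=H]>1-\epsilon$.

\begin{lemma}\label{lem:toprim}
If $(G,\vf,\gamma)$ is resistant, then there is a resistant triple whose group
is primitive and is a section of $G$, and whose epimorphism has a transitive
kernel.
\end{lemma}
\begin{proof}
Among the resistant triples whose groups are sections of $G$, choose one of
least degree, and call it $(G,\vf,\gamma)$ again. Put $N=\ker\vf$.

The pointwise stabilizers of the orbits are normal subgroups with trivial
intersection. By Lemma~\ref{lem:subdirect}, some orbit $O$ has $G_{(O)}\le N$.
So $\vf$ factors through $G^O$, and $\gamma|_O$ gives a resistant triple. By
minimality, $G$ is transitive. If $N$ were intransitive, a point stabilizer
would not map onto $H$, contrary to Lemma~\ref{lem:poly} and
$\epsilon\le1-q$. So $N$ is transitive.

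Suppose that $G$ is imprimitive. Let $\Pi$ be a nontrivial block system and $K$
the kernel of the action on $\Pi$. In both cases below we find a resistant
triple of smaller degree.

\mn
Case 1.\quad $K\le N$. Then $\vf$ factors through the action on $\Pi$. Color
each block by the sum of its colors. This coloring is $q$-diffuse by
Obs.~\ref{obs:basic}(a), and $G_\gamma$ preserves it. So the resulting triple is
resistant.

\mn
Case 2.\quad $K\not\le N$. Then $S\le\vf(K)$. The groups $K_{(B)}$, $B\in\Pi$,
are conjugate under $N$, so they all have the same image in $H$. This image is
normal in $H$ because $G$ permutes these groups. They are normal in $K$ and have
trivial intersection. By Lemma~\ref{lem:subdirect}, their common image is
trivial.

Fix $B\in\Pi$. Both $K$ and $G_{(B)}$ are normal in $G_B$, so
$[K,G_{(B)}]\le K_{(B)}\le N$. Thus $\vf(G_{(B)})$ centralizes $S$ and is
trivial. Since $N$ is transitive, $\vf(G_B)=H$. Hence $\vf$ induces an
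epimorphism $\psi:P\onto H$, where $P=G^B$. We show that $(P,\psi,\gamma|_B)$
is resistant.

Define a \emph{class} to be an $N$-orbit of pairs $(B',y)$, where $B'\in\Pi$ and
$y:B'\to\zzz$. The group $H\cong G/N$ acts on the classes. It fixes the class of
$(B,y)$ if and only if $\psi(P_y)=H$. Form the formal sum of the classes of the
pairs $(B',\gamma|_{B'})$ over all $B'\in\Pi$. It is invariant under
$\vf(G_\gamma)$.

Condition on the colors outside $B$, and write this sum as $z+c$, where $c$ is
the class of $(B,\gamma|_B)$ and $z$ is now fixed. If $z$ is $H$-invariant, then
$z+c$ is $H$-invariant only if $H$ fixes $c$. If $z$ is not $H$-invariant, then
at most one class $c$ makes $z+c$ invariant. For if two distinct classes
$c,c'$ did, then $c-c'$ would be invariant, hence so would $c$, and hence so
would $z$. A class determines the sum of the colors on $B$, so it occurs with
probability at most $q$. Therefore
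\[
 1-\epsilon<\Pr[\vf(G_\gamma)=H]\le
 \max\bigl\{q,\ \Pr[\psi(P_{\gamma|_B})=H]\bigr\}.
\]
As $q\le1-\epsilon$, the triple $(P,\psi,\gamma|_B)$ is resistant.
\end{proof}

\subsection{The primitive case}

We use the classical commutator method of Bochert. It rests on the elementary
inequality (see~\cite[Sec.~1.6]{dm})
\begin{equation}\label{eq:support}
 |\supp([a,b])|\le3\,|\supp(a)\cap\supp(b)|.
\end{equation}

\begin{lemma}[Large supports]\label{lem:support}
Let $P$ have degree $n$, and let $\vf:P\onto H$ have a transitive kernel $N$.
Then every element of $\vf^{-1}(S)\setminus N$ moves at least $n/3$ points.
\end{lemma}
\begin{proof}
Choose such an element $a$ whose support $D$ is as small as possible, and
suppose $|D|<n/3$. Let $g\in P$. As $N$ is transitive, the average of
$|D\cap ugD|$ over $u\in N$ is $|D|^2/n<|D|/3$. By~\eqref{eq:support}, for some
$u\in N$ the commutator of $a$ and $(ug)a(ug)^{-1}$ moves fewer than $|D|$
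points. It belongs to $\vf^{-1}(S)$, so by minimality it belongs to $N$. Thus
$\vf(a)$ commutes with all its conjugates in $H$. They generate a nontrivial
abelian normal subgroup of $H$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
By Fact~\ref{fact:order}, choose $n_0\ge1$ such that $|P|q^{n/6}\le1/2$ for
every primitive group $P$ of degree $n>n_0$ not containing $A_n$. Put
$\epsilon=\min\{1/2,(1-q)^{n_0}\}$. Let $(P,\vf,\gamma)$ be the resistant triple
given by Lemma~\ref{lem:toprim}, with degree $n$ and transitive kernel $N$.

The group $P$ is not solvable, so $n\ge5$. It does not contain $A_n$, since
otherwise $N\ge A_n$ and $|H|\le2$. If $\vf(P_\gamma)=H$, then $P_\gamma$
contains an element that moves at least $n/3$ points, by
Lemma~\ref{lem:support}. By Obs.~\ref{obs:basic}(b), this has probability at
most $|P|q^{n/6}$. Hence $n\le n_0$. Now Lemma~\ref{lem:poly} and the choice of
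$\epsilon$ give
\begin{equation}\label{eq:all}
 \vf(P_\Delta)=H\qquad\text{for every subset $\Delta$ of the domain.}
\end{equation}

Let $R$ be a minimal normal subgroup of $P$. It is transitive. If it were
abelian, then $P$ would be an affine group, and Lemma~\ref{lem:affine} would
contradict~\eqref{eq:all}. So $R$ is nonabelian. Let $C$ be its centralizer in
$P$, and put $H^*=P/C$. A normal subgroup of $P$ that does not centralize $R$
contains $R$. Hence $H^*$ is monolithic, with minimal normal subgroup
$RC/C\cong R$. Clearly $|H^*|\le n_0!$.

The centralizer of a transitive group is semiregular, so $|C|\le n\le|N|$.
Therefore $|H^*|>|H|$ unless $N$ is regular. Suppose $N$ is regular. Then a
point stabilizer $P_u$ is isomorphic to $H$. For $v\ne u$, apply~\eqref{eq:all}
to $\Delta=\{u,v\}$ to get $|P_u\cap P_v|\ge|P_\Delta|/2\ge|P_u|/2$. So all
orbits of $P_u$ have length at most two, and $P_u$ is abelian. This
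contradiction completes the proof.
\end{proof}

\section{Solvable groups: proof of Theorem~\ref{thm:solv}}\label{sec:solv}

We shall find two subgroups that both map onto $H$ and act with disjoint
supports on a family of blocks of bounded size.

Let $G$ be solvable. On each orbit, fix a maximal chain of $G$-invariant
partitions $\Pi_0,\dots,\Pi_h$, from the singletons to the whole orbit. A block
$B\in\Pi_j$ has size $n_j$. For $j\ge1$ it is the union of $d_j=n_j/n_{j-1}$
blocks of $\Pi_{j-1}$, its \emph{children}. The group $P_B$ induced by $G_B$ on
the children is primitive and solvable, and hence affine. Consequently
\begin{equation}\label{eq:affine}
 |P_B|\le d_j^{\,1+\log_2d_j},
\end{equation}
and each non-identity element of $P_B$ moves at least $d_j/2$ children.

\subsection{Types of blocks}

The \emph{type} of a block $B$ is the $G$-orbit of the pair $(B,\gamma|_B)$.
Disjoint blocks have independent types. Let $\beta_j$ be the supremum, over
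blocks $B\in\Pi_j$ and types $\tau$, of the probability that $B$ has type
$\tau$. The next lemma is related to the theorem of Babai and
Pyber~\cite{babaipyber} that groups without large alternating composition
factors have exponentially many orbits on subsets.

\begin{lemma}\label{lem:types}
There is a $c=c(q)>0$ such that $\beta_j\le e^{-cn_j}$ for all $j$.
\end{lemma}
\begin{proof}
Put $f_j=-\log\beta_j$ and $\eta=-\log q$. The colorings of $B$ that have a
given type form a single $G_B$-orbit. So they give rise to at most $|P_B|$
assignments of types to the children. It follows that
\begin{equation}\label{eq:rec}
 f_j\ge d_jf_{j-1}-(1+\log_2d_j)\log d_j.
\end{equation}
Choose an absolute constant $a>0$ with $(1+\log_2d)\log d\le a(d-1)$ for all
$d\ge2$. Choose $d^*\ge2$ with $(1+\log_2d)\log d\le\eta d/2$ for all $d>d^*$.

A type determines the sum of the colors on the block. Hence $f_j\ge\eta$ by
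Obs.~\ref{obs:basic}(a). Moreover, by Fact~\ref{fact:KR} there is an
$n^*=n^*(q)\ge1$ such that $f_j\ge2a$ whenever $n_j>n^*$. Put
$c_1=\eta/(d^*n^*)$.

We have $f_0\ge c_1n_0$. Suppose $n_{j-1}\le n^*$. If $d_j\le d^*$, then
$f_j\ge\eta\ge c_1n_j$. If $d_j>d^*$, then~\eqref{eq:rec} gives
$f_j\ge\eta d_j/2\ge c_1n_j$. This covers all indices up to and including the
first index $s$ with $n_s>n^*$, if there is one.

For $j>s$, inequality~\eqref{eq:rec} gives $f_j-a\ge d_j(f_{j-1}-a)$. Therefore
\[
 f_j\ge\frac{n_j}{n_s}(f_s-a)\ge\frac{n_j}{n_s}\cdot\frac{f_s}2
 \ge\frac{c_1}2n_j.
\]
So $c=c_1/2$ works.
\end{proof}

Call a block $B\in\Pi_j$, $j\ge1$, \emph{active} if some element of $G_B$
preserves $\gamma|_B$ and moves a child of $B$. This depends only on
$\gamma|_B$.

\begin{corollary}\label{cor:active}
There is an integer $b=b(q)\ge2$ such that a block of size $n\ge b$ is active
with probability at most $20^{-n/b}$.
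\end{corollary}
\begin{proof}
If $B\in\Pi_j$ is active, then some non-identity element of $P_B$ preserves the
types of the children. Apply Obs.~\ref{obs:basic}(b) to these types, regarded as
colors. By~\eqref{eq:affine} and Lemma~\ref{lem:types}, the probability is at
most
\[
 |P_B|\,\beta_{j-1}^{d_j/4}\le n^{1+\log_2n}e^{-cn/4}.
\]
Choose $b$ so that this is at most $e^{-cn/8}$ for $n\ge b$, and so that
$e^{-cb/8}\le1/20$.
\end{proof}

\subsection{Comparison with a product measure}

For a finite set $Y$, let $\mu_p$ be the distribution of the subset that
contains each point independently with probability $p$. A family of subsets is
\emph{increasing} if it is closed under supersets. A random subset $R$ of $Y$
is \emph{$p$-dominated} if $\Pr[R\in\calU]\le\mu_p(\calU)$ for every increasing
family $\calU$. It is then $p'$-dominated for all $p'\ge p$. A union of
independent $p$-dominated subsets of disjoint sets is $p$-dominated: replace
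them one at a time by subsets with distribution $\mu_p$.

\begin{lemma}\label{lem:dom}
Let $R,R'$ be random subsets of a set of size $s$ with
$\Pr[R\ne R']\le20^{-s}$. Suppose that $R$ is $p$-dominated, where $p\ge1/4$
and $p+5^{-s}\le1/2$. Then $R'$ is $(p+5^{-s})$-dominated.
\end{lemma}
\begin{proof}
Let $\calU$ be increasing. We may assume that it is neither empty nor the full
power set. By the Margulis--Russo formula~\cite[Sec.~2.4]{grimmett},
\[
 \frac{d}{dx}\mu_x(\calU)=\sum_y\mu_x\{I\mid I\cup\{y\}\in\calU,\
 I\setminus\{y\}\notin\calU\}.
\]
At least one of the families on the right is nonempty. So the derivative is at
least $4^{-s}$ for $1/4\le x\le1/2$. Hence
\[
 \Pr[R'\in\calU]\le\mu_p(\calU)+20^{-s}\le\mu_{p+5^{-s}}(\calU).\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{thm:solv}}

\begin{proof}
On an orbit of length at least $b$, let $t$ be the least index with
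$n_t\ge b$. Call the blocks of $\Pi_t$ \emph{sites} and the blocks of
$\Pi_{t-1}$ \emph{cells}. An orbit of length less than $b$ is declared to be one
cell, and has no sites. Let $K$ be the kernel of the action of $G$ on the set of
all cells. It is solvable and its orbits have length less than $b$. So its
derived length is at most $\log_2(b!)$.

Let $R$ be the set of sites that are contained in an active block; that block
may be the site itself.

\mn
Claim A.\quad $G_\gamma$ fixes (setwise) every cell that does not lie in a site
belonging to $R$.

\medskip
Every $g\in G_\gamma$ fixes each orbit. If it fixes a block that is not active,
then it fixes all children of that block. Claim~A follows by descending from the
orbit to the cell.

\mn
Claim B.\quad $R$ is $1/2$-dominated.

\medskip
By independence it suffices to consider one orbit. A block $B\in\Pi_j$,
$j\ge t$, contains $s_j=n_j/n_t$ sites. It is active with probability at most
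$20^{-s_j}$, by Cor.~\ref{cor:active}. Let $R_B$ be the set of sites that lie in
an active block contained in $B$. This set depends only on $\gamma|_B$. Put
\[
 p_j=\frac14+\sum_{t<i\le j}5^{-s_i}.
\]
The $s_i$ in this sum are distinct integers greater than $1$, so $p_j<1/2$.

We show by induction that $R_B$ is $p_j$-dominated. For $j=t$ this holds because
$1/20\le1/4$. For $j>t$, the union of the sets $R_D$ over the children $D$ of
$B$ is $p_{j-1}$-dominated. It equals $R_B$ unless $B$ is active, so
Lemma~\ref{lem:dom} completes the induction. Taking $B$ to be the whole orbit
proves Claim~B.

\medskip
For a set $I$ of sites, let $G[I]$ be the subgroup that fixes every cell not
lying in a site of $I$. The family $\calU=\{I\mid\vf(G[I])=H\}$ is increasing.
By Claim~A, $G_\gamma\le G[R]$. By Claim~B,
\[
 \mu_{1/2}(\calU)\ge\Pr[R\in\calU]\ge\Pr[\vf(G_\gamma)=H]>\frac12.
\]
So $\calU$ contains more than half of all sets of sites. In particular it
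contains some set $I$ together with its complement $J$. The groups $G[I]$ and
$G[J]$ act on the cells with disjoint supports, so $[G[I],G[J]]\le K$. Both map
onto $H$, and therefore $[H,H]\le\vf(K)$. We may take
$L(q)=1+\lfloor\log_2(b!)\rfloor$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:envelope}, and
of the positive part of Theorem~\ref{thm:closed}.

\section{Sharpness of the thresholds}\label{sec:sharp}

\subsection{The graph $X_0$}

We place a version of the gadget of Cai, F\"urer, and Immerman~\cite{cfi} at
each node of a tree. Let $T$ be the 3-regular tree, rooted at a node $o$, and
let $V=\fff_2^2$. Label each edge $e$ of $T$ by a nonzero linear form
$\lambda_e$ on $V$, so that all three such forms occur at each node. The
vertices of $X_0$ are the pairs $(s,a)$ with $s\in T$ and $a\in V$. Join $(s,a)$
to $(t,a')$ if $e=st$ is an edge of $T$ and $\lambda_e(a)=\lambda_e(a')$. Call
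$\{s\}\times V$ the \emph{fiber} of $s$.

For a two-way infinite path $\ell$ in $T$, define $z_s\in V$ as follows. If
$s\notin\ell$, put $z_s=0$. If $s\in\ell$, let $z_s$ be the nonzero vector
annihilated by the label of the edge at $s$ that is not in $\ell$. For every
edge $e$ at $s$ we have $\lambda_e(z_s)=1$ exactly when $e$ is in $\ell$. So
\[
 g_\ell:(s,a)\mapsto(s,a+z_s)
\]
is a nontrivial automorphism of $X_0$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The graph is 6-regular. Any two vertices of a fiber have a common neighbor, so
it is connected. The label-preserving automorphisms of $T$ and the translations
of $V$ together act transitively on it.

Suppose that a nontrivial automorphism moves only finitely many vertices. Choose
a moved vertex $(s,a)$ with $s$ as far from $o$ as possible. The fibers of two
children of $s$ are fixed pointwise. But $(s,a)$ is determined by its neighbors
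in these two fibers, because $s$ is the only common neighbor of the two children
and two distinct nonzero forms determine $a$. This contradiction proves infinite
motion.

Let $\theta>1/\sqrt2$ be the collision probability. A given nonzero translation
of a fiber consists of two transpositions, so it preserves the coloring with
probability $\theta^2$. For $s\ne o$, call a child $t$ of $s$ \emph{open} if the
coloring of the fiber of $s$ is invariant under the vector $z_s$ that belongs to
a path passing from the parent of $s$ through $s$ to $t$. This depends only on
the fiber of $s$. Starting at any node other than $o$, the open children form a
Galton--Watson process with mean $2\theta^2>1$. It survives with some
probability $\pi>0$.

Hence for each $s\ne o$, with probability at least $\theta^2\pi^2$, there is a
path $\ell$ through $s$ and its two children such that $g_\ell$ preserves the
coloring. These events are independent for nodes with disjoint subtrees. There
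are infinitely many such nodes, so almost surely one of the events occurs.
\end{proof}

The same graph settles Problem~2(a) of~\cite[Sec.~16]{babai}.

\begin{prop}
Root $X_0$ at $(o,0)$. No red/blue coloring with a bounded number of red
vertices in each sphere about the root is asymmetric for the rooted graph.
\end{prop}
\begin{proof}
Suppose each sphere has at most $C$ red vertices. The fiber of a node at depth
$n$ lies in the spheres of radii $n$, $n+1$, and $n+2$. So at most $3C$ of the
$3\cdot2^{n-1}$ nodes at depth $n\ge1$ have a red vertex in their fiber. A
uniformly random ray from $o$ meets such a node at some depth $\ge n$ with
probability at most $C2^{2-n}$. For large $n$ this is less than $1/2$. Then, for
some node $s$ at depth $n$, the rays down from $s$ whose fibers are all blue
have probability greater than $1/2$. There is one through each child of $s$,
and these two rays form a path $\ell$. The automorphism $g_\ell$ fixes the root
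and preserves the coloring.
\end{proof}

\subsection{Relations of higher arity}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:closed}]
Let $T$ now be the rooted tree in which every node has $k-1$ children. Let $G$
be the group of all $z\in\fff_2^T$ such that
\[
 z_s=\sum_{t\text{ a child of }s}z_t\qquad\text{for all }s\in T.
\]
It acts on $T\times\fff_2$ by $(s,a)\mapsto(s,a+z_s)$, and it is compact. It is
$k$-closed, because each equation involves $k$ nodes. It has infinite motion,
because a node with $z_s=1$ has a child with $z_t=1$.

Under a uniform $m$-coloring, the pairs $\{s\}\times\fff_2$ are independently
monochromatic with probability $1/m$. If $k-1>m$, then with positive probability
there is a ray from the root all of whose pairs are monochromatic. The indicator
function of this ray belongs to $G$ and preserves the coloring.
\end{proof}

\begin{remark}
This group is the inverse limit of the groups it induces on the levels of $T$.
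So Babai's theorem on inverse limits, restated below, has no counterpart for
random colorings.
\end{remark}

\section{Inverse limits without CFSG}\label{sec:cfsg}

\begin{theorem}[Babai~{\cite[Theorem 1.2]{babai}}]\label{thm:limit}
Let $G_0\leftarrow G_1\leftarrow\cdots$ be an inverse system of finite
permutation groups on disjoint domains $\Omega_i$. Its limit $\calG$, acting on
$\bigcup_i\Omega_i$, has an asymmetric 2-coloring.
\end{theorem}
\begin{proof}[CFSG-free proof]
A non-identity element of $\calG$ acts nontrivially on $\Omega_i$ for all large
$i$. So for each infinite set $J$ of indices, $\calG$ acts faithfully on
$\Omega(J)=\bigcup_{i\in J}\Omega_i$ as a compact group with infinite motion.
Put $L=L(1/2)$, and partition the indices into infinite sets $J_0,\dots,J_L$.
By Theorem~\ref{thm:envelope}, some 2-coloring of $\Omega(J_0)$ has a solvable
stabilizer of derived length at most $L$.

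We finish with the argument of~\cite[Prop.~1.5]{babai}, coloring
$\Omega(J_1),\dots,\Omega(J_L)$ in turn. Suppose the stabilizer of the coloring
constructed so far is nontrivial, and let $D$ be the last nontrivial term of its
derived series. In the next set $\Omega(J_i)$, color one point of each $D$-orbit
red and all other points blue. An element of $D$ that preserves this coloring
fixes every red point. Since $D$ is abelian, this element fixes $\Omega(J_i)$
pointwise and is trivial. So the new stabilizer meets $D$ trivially, and its
derived length is smaller. After at most $L$ steps the stabilizer is trivial.
\end{proof}

Theorem~\ref{thm:limit} is the only input that depends on CFSG in Lehner's
theorem on locally compact groups~\cite{lehnerLC} and in its list
version~\cite[Theorem 1.2]{lwz}. Those results therefore become CFSG-free too.

\section{Open problems}\label{sec:open}

\begin{enumerate}
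\item For $k\ge3$, is every coloring with independent values and collision
probabilities at most $1/(k-1)$ almost surely asymmetric for the groups in
Theorem~\ref{thm:closed}? Part (b) covers uniform distributions, and the last
example of Section~\ref{sec:sharp} shows that no larger bound is possible.

\item Let $X$ be a connected locally finite graph, with no assumption on its
motion. Is the stabilizer of a uniform random 2-coloring almost surely contained
in the closure of the group of finitely supported automorphisms?

\item What is the least possible value of $L(1/2)$ in
Theorem~\ref{thm:envelope}, and how does the optimal $L(q)$ behave as $q\to1$?

\item Babai~\cite[Theorem 1.3]{babai} proved, using CFSG, that for every
epimorphism from a finite permutation group onto a nonabelian simple group,
some setwise stabilizer has a proper image. Theorem~\ref{thm:mono} proves this
without CFSG when the simple group has order at least $n_0!$. We do not know a
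CFSG-free proof for the finitely many remaining simple groups.
\end{enumerate}

\end{document}
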